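\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator*{\slim}{s\text{-}lim}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[$L^p$ bounds for many body wave operators]{$L^p$ bounds for many body
wave operators with critical interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81U10, 35Q40, 42B15, 47A40}
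\keywords{Wave operators, many body scattering, anyons, inverse square
potentials, dispersive estimates, Mellin transform}

\begin{abstract}
Consider $N$ quantum particles in $\R^d$, coupled by inverse square potentials
and, when $d=2$, by Aharonov--Bohm fluxes. For every $N$, arbitrary masses, and
all couplings satisfying a strict Hardy inequality, we find the exact set of
$1<p<\infty$ for which the wave operators and their adjoints are both bounded
on $L^p$. For anyons, and for repulsive potentials of any strength, every
$1<p<\infty$ is allowed. For attractive potentials the range is determined by
the angular ground states of the clusters. In this range the $N$ body flow
decays from $L^{p'}$ to $L^p$ at the free rate. The proof expresses the Mellin
symbol of the wave operator through the symbols of the subsystems, and uses
neither smallness nor integrability.
\end{abstract}

\maketitle

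\section{Introduction and main results}\label{sec:intro}

The subject of this paper is the scale invariant $N$ body Hamiltonian
\begin{equation}\label{eq:HN}
 \sum_{j=1}^N\frac1{2m_j}\Bigl(-i\nabla_{x_j}+\sum_{l\ne j}\alpha_{jl}
 \frac{(x_j-x_l)^\perp}{|x_j-x_l|^2}\Bigr)^2
 +\sum_{j<l}\frac{a_{jl}}{|x_j-x_l|^2},\qquad x_j\in\R^d,
\end{equation}
where the fluxes $\alpha_{jl}=\alpha_{lj}$ vanish unless $d=2$. With equal
masses, equal fluxes and $a_{jl}=0$, it describes $N$ anyons \cite{LM,LS}.
With $d=1$, equal masses and equal couplings, it is Calogero's model
\cite{Calogero}. For $N\ge3$ and general parameters no explicit
diagonalization is known.

After rescaling each $x_j$ by $\sqrt{2m_j}$, the operator \eqref{eq:HN} belongs
to the following class, with $n=dN$. Let $X_j$ be finitely many proper linear
subspaces of $\R^n$, let $\Sigma$ be their union, and let $\pi_j$ be the
orthogonal projection onto $X_j^\perp$. Set
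\begin{equation}\label{eq:H}
 H=(-i\nabla+\mathbf A)^2+V,\qquad
 \mathbf A=\sum_j\alpha_j\nabla\theta_j,\qquad V(x)=\sum_jV_j(\pi_jx).
\end{equation}
Here $V_j$ is real, smooth on $X_j^\perp\setminus\{0\}$ and homogeneous of
degree $-2$. The real number $\alpha_j$ is zero unless $\dim X_j^\perp=2$, in
which case $\theta_j$ is the polar angle of $\pi_jx$. We assume that, for some
$\varepsilon>0$,
\begin{equation}\label{eq:hardy}
 \langle Hf,f\rangle\ge\varepsilon\|(-i\nabla+\mathbf A)f\|_2^2,
 \qquad f\in C_c^\infty(\R^n\setminus\Sigma),
\end{equation}
and we take the Friedrichs extension from this domain. Condition
\eqref{eq:hardy} is automatic when $V\ge0$. The question is whether
\begin{equation}\label{eq:W}
 W_\pm=W_\pm(H)=\slim_{t\to\pm\infty}e^{itH}e^{it\Delta}
\end{equation}
is bounded on $L^p$ for $p\ne2$. A positive answer carries the $L^p$ theory of
$-\Delta$, and in particular its time decay, over to $H$.

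For two bodies much is known. Short range potentials are covered by the theory
begun by Yajima \cite{Yajima}; see \cite{BS} for later developments.
Strichartz and dispersive estimates for scale invariant potentials with a point
singularity were proved in \cite{BPST,FFFP}, and bounded intertwining operators
were constructed by Miao--Su--Zheng \cite{MSZ} and
Fanelli--Su--Wang--Zhang--Zheng \cite{FSWZZ}. The work closest to ours is that
of D'Ancona, Gao and Zhang \cite{DGZ}. They bound the wave operators of planar
electromagnetic Hamiltonians, which includes the case of two anyons. Estimates
for the wave equation with a potential singular along one subspace appear in
\cite{WXZZ}.

For three or more bodies the $L^2$ scattering theory is classical
\cite{IO,SS}, but there is little $L^p$ theory. Hong \cite{Hong} proved
Strichartz estimates for small pair potentials. In Calogero's integrable model
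the eigenfunctions are given by the Dunkl kernel, for which Langen
\cite{Langen} recently obtained uniform bounds. Outside exactly solvable
situations, we know of no $L^p$ bound for the wave operators of \eqref{eq:HN}
with $N\ge3$ mutually interacting particles, and of no $L^{p'}\to L^p$ decay
estimate for its flow. We prove both for every $N$.

\begin{theorem}[Anyons and repulsive interactions]\label{thm:repulsive}
Let $H$ be as in \eqref{eq:H}, with arbitrary fluxes and all $V_j\ge0$. The
limits \eqref{eq:W} exist and are unitary. For every $1<p<\infty$, they extend
to isomorphisms of $L^p(\R^n)$ with inverses $W_\pm^*$.
\end{theorem}

Attraction can shorten the interval. Call $X$ a \emph{cluster subspace} if it
is the intersection of a nonempty family of the $X_j$. Keeping in \eqref{eq:H}
only the terms with $X_j\supset X$, we obtain an operator
\begin{equation}\label{eq:sub}
 H_X=H^X\otimes I+I\otimes(-\Delta)\quad\text{on }L^2(X^\perp)\otimes L^2(X),
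\end{equation}
where $H^X$ has the form \eqref{eq:H} in dimension $n_X=\dim X^\perp$. For
$n_X\ge3$, let $b_X$ be the lowest eigenvalue of the angular part of $H^X$, and
put
\begin{equation}\label{eq:pstar}
 \sigma_X=\frac{n_X-2}2-\sqrt{b_X+\frac{(n_X-2)^2}4},\qquad
 p_*=\min\Bigl\{\frac{n_X}{\sigma_X}:\ n_X\ge3,\ \sigma_X>0\Bigr\},
\end{equation}
with $\min\emptyset=\infty$. We write $p'$ for the exponent conjugate to $p$.

\begin{theorem}[The exact range]\label{thm:range}
Assume \eqref{eq:hardy}. The limits \eqref{eq:W} exist and are unitary. For
$1<p<\infty$,
\[
 W_\pm\text{ and }W_\pm^*\text{ are both bounded on }L^p(\R^n)
 \quad\Longleftrightarrow\quad p_*'<p<p_*,
\]
and in that case they are inverse to each other on $L^p(\R^n)$.
\end{theorem}

Theorem~\ref{thm:repulsive} is a special case, since $V_j\ge0$ gives $b_X\ge0$
and $p_*=\infty$.

\begin{corollary}[Many body dispersive estimate]\label{cor:dispersive}
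Assume \eqref{eq:hardy} and let $2\le p<p_*$. Then
\[
 \|e^{-itH}f\|_{L^p}\le C|t|^{-n(\frac12-\frac1p)}\|f\|_{L^{p'}},\qquad t\ne0.
\]
For anyons and for repulsive potentials this holds for all $2\le p<\infty$.
\end{corollary}

\begin{remark}[Scope]
Theorem~\ref{thm:repulsive} fails at $p=1,\infty$ already for one nonzero flux
in the plane \cite[Theorem~1.3]{DGZ}. We make no claim about $L^1\to L^\infty$
decay, or about interactions that are not scale invariant.
\end{remark}

The starting idea is taken from \cite{DGZ}. In logarithmic polar coordinates a
scale invariant wave operator becomes a multiplier on a cylinder. Its symbol
is built from a Gamma quotient $U(\tau,\nu)$, which is to be estimated jointly
in the Mellin variable $\tau$ and the Bessel order $\nu$. In our setting the
symbol is
\[
 U(\tau,\Lambda)\,U(\tau,\Lambda_0)^{-1},
\]
where $\Lambda$ and $\Lambda_0$ are the perturbed and free angular operators.
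In \cite{DGZ} the two are compared through eigenfunction asymptotics on the
circle. Nothing similar is available here, because $\Lambda$ is singular along
an arrangement of intersecting subspheres.

We therefore use the Mellin transform in both directions. Near each point of
the sphere, $\Lambda$ is a smooth perturbation of the angular operator of a
subsystem. By induction the wave operators of the subsystems are bounded, so
the values of their symbols are bounded on $L^p$ of the sphere. At angular
frequency $\lambda$, the operator $U(\tau,\Lambda)$ propagates over a distance
of about $\operatorname{arccot}(\tau/\lambda)<\pi$. We cut this distance into a
fixed number of short steps, each of which sees only subsystems. The full
symbol is then a sum of products of subsystem symbols at frozen values of
$\tau$, up to a negligible error.

The link between scattering and propagation to distance $\pi$ on a sphere goes
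back to Cheeger--Taylor \cite{CT} and Melrose--Zworski \cite{MZ}, and to Vasy
\cite{Vasy} for many bodies. Localizing a functional calculus by finite speed
of propagation is the method of Cheeger--Gromov--Taylor \cite{CGT}. The passage
from a multiplier to its values is due to de Leeuw \cite{deLeeuw} and, in the
form used here, to Cl\'ement--Pr\"uss \cite{CP}.

\subsection{Organization of the proof}
Sections~\ref{sec:prelim} and \ref{sec:mellin} set up the angular functional
calculus and the Mellin symbol. Section~\ref{sec:perturb} handles smooth
angular perturbations. Section~\ref{sec:gluing} contains the main step: $L^p$
boundedness of the wave operator can be checked locally on the sphere.
Theorem~\ref{thm:range} is proved in Section~\ref{sec:proof}, and its
consequences are drawn in Section~\ref{sec:applications}.

\section{Angular operators and scattering formulas}\label{sec:prelim}

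Until Section~\ref{sec:proof} we assume $n\ge2$ and write $x=r\omega$, with
$\omega\in\Sph=\Sph^{n-1}$, and $\gamma=(n-2)/2$. A function $\chi$ on $\Sph$
is identified with its extension homogeneous of degree zero, and $\chi(D)$ is
the corresponding Fourier multiplier on $\R^n$. Operators on $\Sph$ act on
$\R^n$ at each fixed radius. We use freely the theorems of Mikhlin, M.~Riesz
and Marcinkiewicz--Zygmund \cite{Grafakos}.

\subsection{Separation of variables}
An \emph{angular operator} is an operator $\Lambda\ge0$ on $L^2(\Sph)$, with
compact resolvent, whose square is the Friedrichs operator of a nonnegative
form
\begin{equation}\label{eq:form}
 \mathfrak b[f]=\int_\Sph|(-i\nabla+A)f|^2+(v+\gamma^2)|f|^2,
 \qquad f\in C_c^\infty(\Sph\setminus\Sigma').
\end{equation}
Here $\Sigma'$ is a closed null set, and the tangent field $A$ and the function
$v$ are real and smooth outside $\Sigma'$. We call $(\Sigma',A,v)$ the
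\emph{coefficients} of $\Lambda$. The free operator $\Lambda_0$ has
coefficients $(\emptyset,0,0)$.

The field $\mathbf A$ in \eqref{eq:H} is homogeneous of degree $-1$ and
orthogonal to $x$. We claim that the restrictions of $(\Sigma,\mathbf A,V)$ to
$\Sph$ are the coefficients of an angular operator. Test \eqref{eq:hardy} on
$r^{-\gamma}g(\log r)f(\omega)$ and let $\|g'\|_2/\|g\|_2\to0$. This gives
\begin{equation}\label{eq:coercive}
 \mathfrak b[f]\ge\varepsilon\bigl(\|(-i\nabla+A)f\|_2^2+\gamma^2\|f\|_2^2\bigr).
\end{equation}
A set bounded in the form norm is thus bounded in
$H^1_{\rm loc}(\Sph\setminus\Sigma)$. By the diamagnetic and Sobolev
inequalities it is also bounded in some $L^q(\Sph)$ with $q>2$. Hence it is
precompact in $L^2(\Sph)$, which proves the claim.

For $\nu>-1$ let $\HH_\nu h(r)=\int_0^\infty J_\nu(r\xi)h(\xi)\xi\,d\xi$ be the
Hankel transform, a unitary involution of $L^2(r\,dr)$, and let
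$h_\nu=\HH_\nu r^2\HH_\nu$. For $\nu\ge0$ this is the Friedrichs extension of
$-\partial_r^2-r^{-1}\partial_r+\nu^2r^{-2}$. For $\mu,\nu>-1$ one has
\begin{equation}\label{eq:scalar}
 \slim_{t\to+\infty}e^{ith_\nu}e^{-ith_\mu}=e^{i\pi(\nu-\mu)/2}\HH_\nu\HH_\mu;
\end{equation}
see \cite[Theorem~4.10]{DR} and \cite[Section~2]{DGZ}.

Let $\Lambda$ be any selfadjoint operator on $L^2(\Sph)$ with an orthonormal
eigenbasis $e_k$ and eigenvalues $0\le\nu_1\le\nu_2\le\cdots$. Define a unitary
operator on $L^2(\R^n)$ by
\[
 \FF_\Lambda\Bigl(\sum_kf_k(r)e_k\Bigr)
 =\sum_ke^{-i\pi\nu_k/2}\bigl(r^{-\gamma}\HH_{\nu_k}r^\gamma f_k\bigr)e_k,
\]
and put
\[
 H_\Lambda=\FF_\Lambda^{-1}r^2\FF_\Lambda,\qquad
 W_\Lambda=\FF_\Lambda^{-1}\FF_{\Lambda_0}.
\]
Let $\mathcal D_\Lambda$ be the span of the functions $h(r)e_k$ with
$h\in C_c^\infty(0,\infty)$. On this space
\begin{equation}\label{eq:polar}
 H_\Lambda=-\partial_r^2-\frac{n-1}r\partial_r+\frac{\Lambda^2-\gamma^2}{r^2}.
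\end{equation}
If $\Lambda$ is the angular operator of $H$, then $\mathcal D_\Lambda$ is a
form core for both $H$ and $H_\Lambda$, so $H=H_\Lambda$. By Bochner's formula,
$\FF_{\Lambda_0}$ is a unimodular multiple of the Fourier transform.
Consequently
\begin{equation}\label{eq:insert}
 \FF_{\Lambda_1}^{-1}\chi\,\FF_{\Lambda_2}
 =W_{\Lambda_1}\,\chi(D)\,W_{\Lambda_2}^*,\qquad\chi\in C^\infty(\Sph).
\end{equation}

The next statement and its proof are those of \cite[Proposition~2.3]{DGZ},
read in dimension $n$.

\begin{proposition}\label{prop:L2}
The wave operator $W_+(H_\Lambda)$ exists and equals $W_\Lambda$.
\end{proposition}

\begin{proof}
Let $\Lambda_0Y=\mu Y$ and $Y=\sum c_ke_k$. Then
\[
 e^{itH_\Lambda}e^{it\Delta}(hY)
 =\sum_kc_k\bigl(r^{-\gamma}e^{ith_{\nu_k}}e^{-ith_\mu}r^\gamma h\bigr)e_k.
\]
The terms are orthogonal and their norms do not depend on $t$. We may therefore
apply \eqref{eq:scalar} term by term, and the limit is $W_\Lambda(hY)$. The
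functions $hY$ span a dense subspace.
\end{proof}

Complex conjugation reverses the fluxes, exchanges $W_+$ and $W_-$, and
preserves $p_*$. It is thus enough to study $W_+$. For $2<s<\infty$, we say that
$\Lambda$ is \emph{$s$-regular} if $W_\Lambda$ is bounded on $L^s(\R^n)$ and on
$L^{s'}(\R^n)$. Then $W_\Lambda$ and $W_\Lambda^*$ are bounded on $L^p$ for
$s'\le p\le s$.

Regularity is gauge invariant. Indeed, let $\varphi\in C^\infty(\Sph;\R)$.
Replacing $A$ by $A+\nabla\varphi$ replaces $\Lambda$ by
$e^{-i\varphi}\Lambda e^{i\varphi}$, and \eqref{eq:insert} gives
\begin{equation}\label{eq:gauge}
 W_{e^{-i\varphi}\Lambda e^{i\varphi}}=e^{-i\varphi}\,W_\Lambda\,(e^{i\varphi})(D).
\end{equation}

\subsection{Finite speed of propagation}
Let $B(\omega,\rho)$ denote a geodesic ball.

\begin{lemma}\label{lem:local}
Suppose that the coefficients of two angular operators $\Lambda,\Lambda'$ agree
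on $B(\omega,3\rho)$. If $f\in L^2(\Sph)$ vanishes outside $B(\omega,\rho)$,
then $\cos(t\Lambda)f=\cos(t\Lambda')f$ for $|t|\le\rho$.
\end{lemma}

\begin{proof}
For smooth real $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ we have
\[
 \mathfrak b[\chi_1f]+\mathfrak b[\chi_2f]
 =\mathfrak b[f]+\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)|f|^2.
\]
Since $\mathfrak b\ge0$, multiplication by a smooth function is bounded on the
form domain. Moreover,
$\Re\mathfrak b[e^gf,e^{-g}f]=\mathfrak b[f]-\|f\nabla g\|_2^2$ for smooth real
$g$. Hence $\|e^{g}e^{-t\Lambda^2}e^{-g}\|_{2\to2}\le e^{t\|\nabla g\|_\infty^2}$,
and optimizing in $g$ gives the Davies--Gaffney estimate
\begin{equation}\label{eq:DG}
 \|\ind_Ee^{-t\Lambda^2}\ind_F\|_{2\to2}\le e^{-\operatorname{dist}(E,F)^2/4t}.
\end{equation}
This is equivalent to propagation of $\cos(t\Lambda)$ with speed at most one
\cite{Sikora}. The same holds for $\Lambda'$.

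By density we may take $f\in C_c^\infty(B(\omega,\rho)\setminus\Sigma')$. For
$|t|\le\rho$, the function $\cos(t\Lambda')f$ is supported in
$\overline{B(\omega,2\rho)}$. Inserting a cutoff in the forms shows that it
belongs to the domain of $\Lambda^2$, and that $\Lambda^2$ and $\Lambda'^2$
agree on it. The claim follows from uniqueness for the wave equation of
$\Lambda^2$.
\end{proof}

The same proof applies to nonnegative forms of this type on $\R^n$. Given
$\rho>0$ and $m\ge2$, we also fix an even function $G_m$ such that
\begin{equation}\label{eq:G}
 G_m(x)\simeq(1+|x|)^{-m},\qquad\operatorname{supp}\widehat G_m\subset[-\rho,\rho].
\end{equation}
One may take the convolution of $(1+|x|)^{-m}$ with the square of a nonzero real
even Schwartz function whose Fourier transform is supported in
$[-\rho/2,\rho/2]$.

\subsection{Spectral multipliers on the sphere}
For $2<s<\infty$ consider the Sobolev inequality
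\begin{equation}\label{eq:sobolev}
 \|(1+\lambda^{-2}\Lambda^2)^{-n}\|_{L^2(\Sph)\to L^s(\Sph)}
 \le C\lambda^{(n-1)(\frac12-\frac1s)},\qquad\lambda\ge1.
\end{equation}

\begin{lemma}\label{lem:sobolev}
Let $\Lambda$ be an angular operator and $2<s<\infty$.
\begin{enumerate}
\item[(i)] If $W_\Lambda$ is bounded on $L^s$, then $(1+H_\Lambda)^{-n}$ is
bounded from $L^2$ to $L^s$, and \eqref{eq:sobolev} holds.
\item[(ii)] If $e^{-H_\Lambda}$ maps $L^2$ into $L^s$, then $\nu_1>\gamma-n/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply the Euclidean Sobolev inequality to $W_\Lambda^*F$. By intertwining,
\[
 \|F\|_s\le C\lambda^{n(\frac12-\frac1s)}\|(1+\lambda^{-2}H_\Lambda)^nF\|_2 .
\]
This proves the first assertion. Now take $F=\eta(\lambda(r-1))f(\omega)$,
where $0\ne\eta\in C_c^\infty(-\frac12,\frac12)$ and $f$ is a finite sum of
eigenfunctions. Then $\|F\|_s\simeq\lambda^{-1/s}\|f\|_s$. By \eqref{eq:polar},
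the norm on the right is at most
$C\lambda^{-1/2}\|(1+\lambda^{-2}\Lambda^2)^nf\|_2$. This gives
\eqref{eq:sobolev}.

(ii) The operator $e^{-H_\Lambda}$ maps $r^{\nu_1-\gamma}e^{-r^2}e_1\in L^2$ to
$5^{-\nu_1-1}r^{\nu_1-\gamma}e^{-r^2/5}e_1$. The latter function can belong to
$L^s$ only if $s(\nu_1-\gamma)+n>0$.
\end{proof}

Fix an even $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on
$[-1,1]$. Let $\lambda_0=4n$. For $\lambda\in\{2\lambda_0,4\lambda_0,\dots\}$
put
\[
 \beta_\lambda(x)=\phi(x/\lambda)-\phi(2x/\lambda),\qquad
 \tilde\beta_\lambda(x)=\phi(x/(2\lambda))-\phi(4x/\lambda).
\]
Then $\tilde\beta_\lambda\beta_\lambda=\beta_\lambda$, and
$\tilde\beta_\lambda$ is supported in $\lambda/4\le|x|\le4\lambda$.

\begin{lemma}\label{lem:calculus}
Let the angular operator $\Lambda$ satisfy \eqref{eq:sobolev}, and let
$s'<p<s$. Then
\begin{equation}\label{eq:mikhlin}
 \|F(\Lambda)\|_{p\to p}\le C\max_{l\le n}\sup_{x\ge\nu_1}(1+x)^l|F^{(l)}(x)|.
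\end{equation}
For $b_\lambda=\beta_\lambda(\Lambda)$ or
$b_\lambda=\tilde\beta_\lambda(\Lambda)$ we have
\begin{equation}\label{eq:LP}
\begin{gathered}
 \|(b_\lambda f)\|_{L^p(\ell^2)}\le C\|f\|_p,\qquad
 \Bigl\|\sum_\lambda b_\lambda f_\lambda\Bigr\|_p\le C\|(f_\lambda)\|_{L^p(\ell^2)},\\
 \|(b_\lambda f_\lambda)\|_{L^p(\ell^2)}\le C\|(f_\lambda)\|_{L^p(\ell^2)}.
\end{gathered}
\end{equation}
Finally, $\phi(\Lambda/R)\to I$ strongly on $L^p(\Sph)$ as $R\to\infty$, and
$\mathcal D_\Lambda$ is dense in $L^2\cap L^p(\R^n)$.
\end{lemma}

\begin{proof}
By \eqref{eq:sobolev} and duality,
$\|e^{-t\Lambda^2}\|_{s'\to s}\le C|B(\omega,\sqrt t)|^{1/s-1/s'}$ for all
$t>0$. Interpolation with \eqref{eq:DG} gives, for $2<q<s$,
\[
 \|\ind_{B(\omega,\sqrt t)}e^{-t\Lambda^2}\ind_{B(\omega',\sqrt t)}\|_{q'\to q}
 \le C|B(\omega,\sqrt t)|^{\frac1q-\frac1{q'}}
 e^{-c\operatorname{dist}(\omega,\omega')^2/t}.
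\]
Blunck's theorem \cite[Theorem~1.1]{Blunck} states that, under this estimate on
a doubling space of dimension $n-1$, every spectral multiplier satisfying
H\"ormander's condition of order greater than $n/2$ is bounded on $L^p$ for
$q'<p<q$. Extending $F$ to $[0,\nu_1]$ by its Taylor polynomial, we obtain
\eqref{eq:mikhlin}.

The sums $\sum\pm b_\lambda$ are therefore uniformly bounded, and Khintchine's
inequality gives the first estimate in \eqref{eq:LP}. The second is its dual.
For the third, extend the first to $\ell^2$ valued functions and keep the
diagonal terms. Strong convergence holds on bounded functions, by interpolation
between convergence in $L^2$ and the uniform bounds \eqref{eq:mikhlin}, and then
on all of $L^p$. The density statement follows from it.
\end{proof}

\section{The Mellin symbol and its values}\label{sec:mellin}

Fix $1<p<\infty$ and put $\delta=n/p-n/2$. The map
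\[
 \UU f(u,\omega)=e^{nu/p}f(e^u\omega)
\]
is an isometry of $L^p(\R^n)$ onto $L^p(\R\times\Sph)$. For functions on the
cylinder, a hat denotes the Fourier transform in $u$, with kernel $e^{-iu\tau}$.
Fix $x_0\in[0,n]$ such that
\begin{equation}\label{eq:x0}
 x_0+1>|\delta|.
\end{equation}
Since $|\delta|<n/2$, the choice $x_0=\gamma$ is always allowed. For
$\tau\in\R$ and $x$ in the convex region
$\Omega=\{x\in\C:\Re x\ge x_0,\ |\Im x|\le\Re x\}$, define
\begin{equation}\label{eq:U}
 U(\tau,x)=c(\tau)\,e^{i\pi x/2}\frac{\Gamma(w_+)}{\Gamma(w_-)},\qquad
 w_\pm=\frac{x+1\pm(\delta-i\tau)}2,
\end{equation}
where $c(\tau)$ is chosen so that $U(\tau,n)=1$. Let $L=\log U$, with
$L(\tau,n)=0$.

\begin{lemma}[Mellin symbol]\label{lem:symbol}
Let $T=\FF_{\Lambda_1}^{-1}\chi\FF_{\Lambda_2}$. Suppose that
$\Lambda_1e=\nu e$ and $\Lambda_2Y=\mu Y$, with $\mu,\nu\ge x_0$. For
$h\in C_c^\infty(0,\infty)$, the function
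$u\mapsto\langle\UU T(hY)(u,\cdot),e\rangle_{L^2(\Sph)}$ decays exponentially
and has Fourier transform
\[
 \frac{U(\tau,\nu)}{U(\tau,\mu)}\,\langle\chi Y,e\rangle\,\widehat{\UU h}(\tau).
\]
\end{lemma}

\begin{proof}
The component of $T(hY)$ along $e$ is
$\langle\chi Y,e\rangle e^{i\pi(\nu-\mu)/2}r^{-\gamma}\HH_\nu\HH_\mu r^\gamma h$.
By \cite[Proposition~3.1]{DGZ}, for $g\in C_c^\infty(0,\infty)$ and
$-\nu<\Re z<\mu+2$, one has $\HH_\nu\HH_\mu g=O(r^{-\Re z})$ and
\[
 \int_0^\infty(\HH_\nu\HH_\mu g)\,r^{z-1}dr
 =\frac{\Gamma(\frac{\nu+z}2)\Gamma(\frac{\mu+2-z}2)}
 {\Gamma(\frac{\nu+2-z}2)\Gamma(\frac{\mu+z}2)}\int_0^\infty g\,r^{z-1}dr.
\]
Take $g=r^\gamma h$ and $z=n/p-\gamma-i\tau=1+\delta-i\tau$. This point lies in
the strip by \eqref{eq:x0}.
\end{proof}

\begin{lemma}[Joint estimates]\label{lem:gamma}
For real $x\ge x_0$ we have $L(\tau,x)\to0$ as $\tau\to+\infty$, and
\begin{align}
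 |U(\tau,x)|^{\pm1}&\le C(1+x)^{n/2},\label{eq:size}\\
 |\partial_x^l\partial_\tau L(\tau,x)|
 &\le C_l\frac{(1+x)^{2-l}}{(1+x+|\tau|)^2},\qquad l\ge1.\label{eq:mixed}
\end{align}
For all $x\in\Omega$,
\begin{equation}\label{eq:complex}
 |\partial_\tau L(\tau,x)|\le C\Bigl(\frac{1+|x|}{1+|\tau|}\Bigr)^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
On $\Omega$ the real parts of $w_\pm$ have a positive lower bound, and
$|w_\pm|\simeq1+|x|+|\tau|$. For real $x$ we have $w_+=\overline{w_-}+\delta$,
so Stirling's formula gives
$|\Gamma(w_+)/\Gamma(w_-)|\simeq(1+x+|\tau|)^\delta$. This implies
\eqref{eq:size}. With $\psi=\Gamma'/\Gamma$,
\[
 \partial_xL=\frac{i\pi}2+\frac{\psi(w_+)-\psi(w_-)}2,\qquad
 \partial_x\partial_\tau L=-\frac i4\bigl(\psi'(w_+)+\psi'(w_-)\bigr).
\]
We use the standard estimates $\psi(w)=\log w+O(|w|^{-1})$,
$\psi'(w)=w^{-1}+O(|w|^{-2})$ and $\psi^{(l)}(w)=O(|w|^{-l})$. As
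$\tau\to+\infty$ we have $\arg w_\pm\to\mp\pi/2$. Hence $\partial_xL\to0$
locally uniformly in $x$, and so $L\to0$.

Since $w_+^{-1}+w_-^{-1}=(x+1)/(w_+w_-)$, we have on $\Omega$
\[
 |\partial_x\partial_\tau L|\le\frac{C(1+|x|)}{(1+|x|+|\tau|)^2}
 \le\frac{C(1+|x|)^{1/2}}{(1+|\tau|)^{3/2}}.
\]
This gives \eqref{eq:mixed} for $l=1$, and integration from $n$ to $x$ gives
\eqref{eq:complex}. For $l\ge2$, \eqref{eq:mixed} follows from the bound on
$\psi^{(l)}$.
\end{proof}

We set $L(+\infty,x)=0$ and $U(+\infty,x)=1$. For a bounded function $S(\tau)$
whose values are operators on $L^2(\Sph)$, let $S(D_u)$ be the corresponding
multiplier on $L^2(\R\times\Sph)$. If $S$ is piecewise $C^1$, let $\|S\|_{BV}$
be the sum of its supremum and its total variation, both taken in the operator
norm on $L^p(\Sph)$. We shall use Stechkin's inequality
\begin{equation}\label{eq:BV}
 \|S(D_u)\|_{L^p(\R\times\Sph)\to L^p(\R\times\Sph)}\le C_p\|S\|_{BV}.
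\end{equation}
It follows from the formula
$S(\tau)=S(+\infty)-\int\ind_{(-\infty,t)}(\tau)\,dS(t)$, Minkowski's
inequality and the theorem of M.~Riesz.

The next lemma goes in the opposite direction, from an operator to its symbol.
The argument is that of \cite{deLeeuw,CP}.

\begin{lemma}[Frozen symbols]\label{lem:freeze}
Let $\Lambda_1,\Lambda_2\ge\gamma$ be $s$-regular angular operators, let
$s'<p<s$, and let $\chi\in C^\infty(\Sph)$. For $R\ge1$ put
\[
 \Theta(\tau)=\phi(\Lambda_1/R)\,U(\tau,\Lambda_1)\,\chi\,
 U(\tau,\Lambda_2)^{-1}\phi(\Lambda_2/R).
\]
For all finite sequences $\tau_k\in\R$ and $f_k\in L^p(\Sph)$,
\[
 \|(\Theta(\tau_k)f_k)\|_{L^p(\ell^2)}
 \le C\|\chi(D)\|_{p\to p}\,\|(f_k)\|_{L^p(\ell^2)},
\]
with $C$ independent of $R$, of $\chi$ and of the sequences.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sobolev} the eigenfunctions of $\Lambda_1$ and $\Lambda_2$
lie in $L^s$. In these eigenbases $\Theta$ is a finite matrix, whose entries are
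smooth and of bounded variation. By Lemma~\ref{lem:symbol} and
\eqref{eq:insert},
\[
 \Theta(D_u)=\UU\,\phi(\Lambda_1/R)\,W_{\Lambda_1}\chi(D)W_{\Lambda_2}^*\,
 \phi(\Lambda_2/R)\,\UU^{-1}.
\]
By regularity and \eqref{eq:mikhlin}, this operator has norm at most
$C\|\chi(D)\|_{p\to p}$ on $L^p$, and hence on $L^p(\ell^2)$.

Choose $g$ with $\widehat g\in C_c^\infty(\R)$ and $\|g\|_p=1$. Apply the last
bound to the functions $e^{i\tau_ku}g(\epsilon u)f_k(\omega)$ and rescale $u$.
We get
\[
 \bigl\|\bigl(\Theta(\tau_k+\epsilon D_u)(gf_k)\bigr)\bigr\|_{L^p(\ell^2)}
 \le C\|\chi(D)\|_{p\to p}\,\|(f_k)\|_{L^p(\ell^2)}.
\]
As $\epsilon\to0$, the finitely many angular components of
$\Theta(\tau_k+\epsilon D_u)(gf_k)$ converge in the Schwartz space to those of
$g\,\Theta(\tau_k)f_k$. This proves the lemma.
\end{proof}

\section{Smooth angular perturbations}\label{sec:perturb}

We first add a constant to the angular potential. For the circle, compare
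\cite[Lemma~A.1]{DGZ}.

\begin{lemma}\label{lem:constant}
Let $\Lambda$ be an angular operator with lowest eigenvalue $\nu_1$, let
$\kappa>0$, and put $\Lambda'=(\Lambda^2+\kappa)^{1/2}$. Suppose that one of
$\Lambda,\Lambda'$ is $s$-regular. If $2<p<s$ and $\nu_1>\gamma-n/p$, then both
are $p$-regular.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:sobolev} holds for one of the two operators, and hence for
both. The assumption on $\nu_1$ gives \eqref{eq:x0} with
$x_0=\min\{\nu_1,\gamma\}$, for $p$ and for $p'$. By Lemma~\ref{lem:symbol}, on
$\mathcal D_\Lambda$ the operator $\FF_{\Lambda'}^{-1}\FF_\Lambda$ has the
symbol $e^{\ell(\tau,\Lambda)}$, where
\[
 \ell(\tau,x)=\eta(x)\int_0^1\partial_xL(\tau,x+t\eta(x))\,dt,\qquad
 \eta(x)=\sqrt{x^2+\kappa}-x.
\]
Since $|\eta^{(l)}(x)|\le C_l(1+x)^{-1-l}$, estimate \eqref{eq:mixed} gives
\[
 |\partial_x^l\partial_\tau\ell|\le C_l(1+x)^{-l}(1+|\tau|)^{-2},\qquad l\ge0.
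\]
Integrating from $\tau=+\infty$, we get $|\partial_x^l\ell|\le C_l(1+x)^{-l}$.
By \eqref{eq:mikhlin} the symbol has finite $BV$ norm. Thus
$\FF_{\Lambda'}^{-1}\FF_\Lambda=W_{\Lambda'}W_\Lambda^*$ is bounded on $L^p$,
and likewise on $L^{p'}$. By duality so is its inverse, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
Let $\Lambda$ be an $s$-regular angular operator with $\Lambda^2\ge\gamma^2+1$,
and let $2<p<s$. There is $\epsilon_0\in(0,\frac14)$ such that
$(\Lambda^2+q)^{1/2}$ is $p$-regular whenever $q\in C^\infty(\Sph;\R)$ and
$\|q(D)\|_{p\to p}\le\epsilon_0$.
\end{lemma}

\begin{proof}
We have $\|q\|_\infty\le\|q(D)\|_{p\to p}=\|q(D)\|_{p'\to p'}$. We prove the
bound on $L^p$; the proof for $L^{p'}$ is the same. Take $x_0=\gamma$.

\emph{Step 1: a differential equation for the symbol.} Put
\[
 q_R=\phi(\Lambda/R)\,q\,\phi(\Lambda/R),\quad
 \Lambda_R=(\Lambda^2+q_R)^{1/2},\quad
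 M(\tau)=U(\tau,\Lambda_R)U(\tau,\Lambda)^{-1}.
\]
The operators $\Lambda_R$ and $\Lambda$ differ only on a finite dimensional
spectral subspace of $\Lambda$. All the identities below therefore reduce to
identities between matrices. We have $M(+\infty)=I$ and $M'=MK$, where
\[
 K(\tau)=U(\tau,\Lambda)\bigl[\partial_\tau L(\tau,\Lambda_R)
 -\partial_\tau L(\tau,\Lambda)\bigr]U(\tau,\Lambda)^{-1}.
\]
Conjugation by $U(\tau,\Lambda)$ fixes $\Lambda^2$. It turns $q_R$ into the
operator $\Theta(\tau)$ of Lemma~\ref{lem:freeze}, with
$\Lambda_1=\Lambda_2=\Lambda$ and $\chi=q$. The spectra of $\Lambda^2$ and
$\Lambda_R^2$ lie in $[\gamma^2+\frac34,\infty)$, and $\sqrt\zeta\in\Omega$ when
$\Re\zeta\ge\gamma^2+\frac12$. Cauchy's formula gives
\begin{equation}\label{eq:K}
 K(\tau)=\frac1{2\pi i}\int_{\Re\zeta=\gamma^2+\frac12}
 \partial_\tau L(\tau,\sqrt\zeta)
 \bigl[(\Lambda^2+\Theta(\tau)-\zeta)^{-1}-(\Lambda^2-\zeta)^{-1}\bigr]d\zeta.
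\end{equation}
The contour can be closed because the integrand is $O(|\zeta|^{-5/4})$, by
\eqref{eq:complex}.

\emph{Step 2: bounds uniform in $R$.} On the line of integration,
\eqref{eq:mikhlin} gives $\|(\Lambda^2-\zeta)^{-1}\|_{p\to p}\le C/|\zeta|$.
Lemma~\ref{lem:freeze} gives $\|\Theta(\tau)\|_{p\to p}\le C\epsilon_0$. For
small $\epsilon_0$, the Neumann series then bounds the bracket in \eqref{eq:K}
by $C|\zeta|^{-2}$ on $L^p(\Sph)$. By \eqref{eq:complex},
\[
 \|K(\tau)\|_{p\to p}\le C(1+|\tau|)^{-3/2}.
\]
Gronwall's inequality shows that $\|M\|_{BV}\le C$. By Lemma~\ref{lem:symbol}
and \eqref{eq:BV}, the operators $\FF_{\Lambda_R}^{-1}\FF_\Lambda$ are bounded
on $L^p(\R^n)$ uniformly in $R$.

\emph{Step 3: removal of the cutoff.} Let $\Lambda'=(\Lambda^2+q)^{1/2}$. Since
$q_R\to q$ strongly, $F(\Lambda_R)\to F(\Lambda')$ strongly for every bounded
continuous $F$. For the exponent $2$, the function \eqref{eq:U} has modulus one.
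Lemma~\ref{lem:symbol} with that exponent, Plancherel's theorem and dominated
convergence show that
$\FF_{\Lambda_R}^{-1}\FF_\Lambda\to\FF_{\Lambda'}^{-1}\FF_\Lambda$ strongly on
$L^2$. By Fatou's lemma the limit is bounded on $L^p$. Hence so is
$W_{\Lambda'}=\FF_{\Lambda'}^{-1}\FF_\Lambda W_\Lambda$.
\end{proof}

\section{From local models to the wave operator}\label{sec:gluing}

\begin{proposition}[Regularity is local]\label{prop:gluing}
Let $\Lambda\ge\gamma$ be an angular operator. Suppose that every point of
$\Sph$ has a neighbourhood on which the coefficients of $\Lambda$ agree with
those of an $s$-regular angular operator bounded below by $\gamma$. Then
$W_\Lambda$ is bounded on $L^p(\R^n)$ for all $s'<p<s$.
\end{proposition}

\begin{proof}
Fix $p$ and take $x_0=\gamma$.

\emph{Step 1: localization.} By compactness and Lemma~\ref{lem:local}, there
are finitely many $s$-regular operators $\Lambda_a\ge\gamma$, a smooth partition
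of unity $\chi_a$, and $\rho>0$, such that
$\cos(t\Lambda)\chi_a=\cos(t\Lambda_a)\chi_a$ for $|t|\le\rho$. For a bounded
function $F$ write
\[
 F^\sharp=\sum_aF(\Lambda_a)\chi_a.
\]
By Fourier inversion,
\begin{equation}\label{eq:sharp}
 F(\Lambda)=F^\sharp\quad\text{if $F\in L^1(\R)$ is even and }
 \operatorname{supp}\widehat F\subset[-\rho,\rho].
\end{equation}
Each $\Lambda_a$ satisfies \eqref{eq:sobolev}. Taking
$F=G_{2n}(\cdot/\lambda)$ in \eqref{eq:sharp}, we see that $\Lambda$ does too.
Lemma~\ref{lem:calculus} therefore applies to all these operators.

From now on let $G=G_{3n+2}$ and
$Z_a(\tau)=G(\Lambda_a)U(\tau,\Lambda_a)^{-1}$. By \eqref{eq:size},
\eqref{eq:complex}, \eqref{eq:sobolev} and duality,
\begin{equation}\label{eq:smoothing}
 \|Z_a(\tau)\|_{p\to2}+(1+|\tau|)^{3/2}\|Z_a'(\tau)\|_{p\to2}\le C,\qquad
 \|\beta_\lambda(\Lambda)\|_{2\to p}\le C\lambda^{2n}.
\end{equation}

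\emph{Step 2: short steps.} Let $J$ be a large integer and put
$c_j=\cot(\pi j/J)$, so that $c_0=+\infty$ and $c_J=-\infty$. For each
$\lambda$, the intervals
\[
 I_{\lambda,j}=(\lambda c_j,\lambda c_{j-1}),\qquad1\le j\le J,
\]
cover $\R$ up to a finite set, and
$\int_{I_{\lambda,j}}\lambda(\lambda^2+\tau^2)^{-1}d\tau=\pi/J$. Given
$\tau\in I_{\lambda,j}$, put $\tau_k=\lambda c_k$ for $0\le k<j$, and
$\tau_j=\tau$. For $1\le k\le j$ define even functions $F_k$ by
\[
 F_k(x)=\tilde\beta_\lambda(x)e^{\ell_k(x)},\qquad
 \ell_k(x)=L(\tau_k,x)-L(\tau_{k-1},x),\qquad x>0.
\]
Since $L(\tau_0,x)=0$,
\begin{equation}\label{eq:product}
 \beta_\lambda(\Lambda)U(\tau,\Lambda)
 =\beta_\lambda(\Lambda)F_1(\Lambda)\cdots F_j(\Lambda).
\end{equation}
By \eqref{eq:size} we have $|F_k|\le C\lambda^n$. Integration of
\eqref{eq:mixed} in $\tau$ gives
\[
 |\ell_k^{(l)}(x)|\le C_lJ^{-1}\lambda^{1-l},\qquad
 l\ge1,\quad\lambda/4\le x\le4\lambda,
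\]
with $C_l$ independent of $J$, $\lambda$ and $\tau$. Fix $J$ so that
$|\ell_k'|\le\rho/4$. This choice does not depend on $\lambda$.

For $|t|\ge\rho/2$ we now have $|\ell_k'\pm it|\ge|t|/2$. In the integral
\[
 \int_0^\infty x^l\tilde\beta_\lambda(x)e^{\ell_k(x)\pm itx}dx,
\]
each integration by parts with $(\ell_k'\pm it)^{-1}\partial_x$ gains a factor
$(\lambda|t|)^{-1}$. Hence, for all $l$ and $m$,
\[
 |\partial_t^l\widehat F_k(t)|\le C_{l,m}(\lambda|t|)^{-m},\qquad|t|\ge\rho/2.
\]
Within $I_{\lambda,j}$ only $F_j$ depends on $\tau$, and
$\partial_\tau F_j=F_j\,\partial_\tau L$. On its support,
$|\partial_x^l\partial_\tau L|\le C_l\lambda^{2-l}(1+|\tau|)^{-3/2}$ for all
$l\ge0$. The same argument therefore applies to
$(1+|\tau|)^{3/2}\partial_\tau F_j$. Define $r_k$ by
$\widehat r_k(t)=(1-\phi(2t/\rho))\widehat F_k(t)$. We conclude that
\begin{equation}\label{eq:rk}
 \|r_k/G\|_\infty+(1+|\tau|)^{3/2}\|\partial_\tau r_k/G\|_\infty
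 \le C_m\lambda^{-m}.
\end{equation}
Applying \eqref{eq:sharp} to $F_k-r_k$ and to $G$, we obtain the exact identity
\begin{equation}\label{eq:onestep}
 F_k(\Lambda)-F_k^\sharp=r_k(\Lambda)-r_k^\sharp
 =\sum_aR_{k,a}\,G(\Lambda_a)\chi_a,
\end{equation}
where $R_{k,a}=(r_k/G)(\Lambda)-(r_k/G)(\Lambda_a)$.

\emph{Step 3: the error terms.} Let
$\Pi=F_1(\Lambda)\cdots F_{j-1}(\Lambda)$ and
$\Pi^\sharp=F_1^\sharp\cdots F_{j-1}^\sharp$, empty products being the identity.
By \eqref{eq:onestep},
\begin{equation}\label{eq:difference}
\begin{gathered}
 \Pi F_j(\Lambda)-\Pi^\sharp F_j^\sharp=\sum_aR_a(\tau)\,G(\Lambda_a)\chi_a,\\
 R_a(\tau)=(\Pi-\Pi^\sharp)(F_j/G)(\Lambda_a)+\Pi R_{j,a}.
\end{gathered}
\end{equation}
There are at most $J$ factors, each of polynomial size in $\lambda$.
Telescoping $\Pi-\Pi^\sharp$ and using \eqref{eq:rk}--\eqref{eq:onestep}, we get
\[
 \|R_a(\tau)\|_{2\to2}+(1+|\tau|)^{3/2}\|R_a'(\tau)\|_{2\to2}\le C_m\lambda^{-m}
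\]
on each $I_{\lambda,j}$. Put
$E_{\lambda,a}(\tau)=\beta_\lambda(\Lambda)R_a(\tau)Z_a(\tau)$. This function
has at most $J$ jumps, so \eqref{eq:smoothing} gives
\begin{equation}\label{eq:error}
 \|E_{\lambda,a}\|_{BV}\le C\lambda^{-1}.
\end{equation}
For the low frequencies put
\[
 E_{0,a}(\tau)=\phi(\Lambda/\lambda_0)U(\tau,\Lambda)G(\Lambda)^{-1}Z_a(\tau).
\]
Its $BV$ norm is finite by \eqref{eq:smoothing}, \eqref{eq:sobolev} and
Lemma~\ref{lem:gamma}. Since $G(\Lambda)=G^\sharp$,
\begin{equation}\label{eq:low}
 \phi(\Lambda/\lambda_0)U(\tau,\Lambda)
 =\sum_aE_{0,a}(\tau)U(\tau,\Lambda_a)\chi_a.
\end{equation}

\emph{Step 4: the main terms.} Expand $\Pi^\sharp F_j^\sharp$ as the sum of the
products
\[
 F_1(\Lambda_{a_1})\chi_{a_1}F_2(\Lambda_{a_2})\chi_{a_2}\cdots
 F_j(\Lambda_{a_j})\chi_{a_j}
\]
over all words $\mathbf a=(a_1,\dots,a_j)$. For $k<j$, group $\chi_{a_k}$ with
the factor $U(\tau_k,\Lambda_{a_k})$ on its left and the factor
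$U(\tau_k,\Lambda_{a_{k+1}})^{-1}$ on its right. The product becomes
\[
 Q_{\lambda,\mathbf a}\,U(\tau,\Lambda_{a_j})\chi_{a_j},
\]
where, with $\Theta_{a,b}(t)=U(t,\Lambda_a)\chi_aU(t,\Lambda_b)^{-1}$,
\begin{multline}\label{eq:Q}
 Q_{\lambda,\mathbf a}=\tilde\beta_\lambda(\Lambda_{a_1})\,
 \Theta_{a_1,a_2}(\lambda c_1)\,\tilde\beta_\lambda(\Lambda_{a_2})\,
 \Theta_{a_2,a_3}(\lambda c_2)\cdots\\
 \cdots\Theta_{a_{j-1},a_j}(\lambda c_{j-1})\,\tilde\beta_\lambda(\Lambda_{a_j}).
\end{multline}
For $j=1$ this means
$Q_{\lambda,\mathbf a}=\tilde\beta_\lambda(\Lambda_{a_1})$. The operator
$Q_{\lambda,\mathbf a}$ does not depend on $\tau$. For
$R\in\{2\lambda_0,4\lambda_0,\dots\}$ define
\[
 P_{\mathbf a}(\tau)=\sum_{\lambda\le R}\ind_{I_{\lambda,j}}(\tau)\,
 \beta_\lambda(\Lambda)Q_{\lambda,\mathbf a}.
\]

Because of the neighbouring cutoffs, we may replace each $\Theta_{a,b}$ in
\eqref{eq:Q} by $\phi(\Lambda_a/(4R))\Theta_{a,b}\phi(\Lambda_b/(4R))$. These
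operators are covered by Lemma~\ref{lem:freeze}. For
$g\in L^2\cap L^p(\R\times\Sph)$ we then have
\begin{equation}\label{eq:main}
\begin{aligned}
 \|P_{\mathbf a}(D_u)g\|_p
 &\le C\bigl\|\bigl(Q_{\lambda,\mathbf a}\ind_{I_{\lambda,j}}(D_u)g
   \bigr)_{\lambda\le R}\bigr\|_{L^p(\ell^2)}\\
 &\le C\bigl\|\bigl(\ind_{I_{\lambda,j}}(D_u)\tilde\beta_\lambda(\Lambda_{a_j})g
   \bigr)_{\lambda\le R}\bigr\|_{L^p(\ell^2)}\\
 &\le C\bigl\|\bigl(\tilde\beta_\lambda(\Lambda_{a_j})g
   \bigr)_{\lambda\le R}\bigr\|_{L^p(\ell^2)}\le C\|g\|_p.
\end{aligned}
\end{equation}
The first and last inequalities come from \eqref{eq:LP}. The second uses
Lemma~\ref{lem:freeze} and the third estimate of \eqref{eq:LP}, each $j-1$
times, at fixed $u$. The third is the $\ell^2$ valued theorem of M.~Riesz for
arbitrary intervals, applied at fixed $\omega$. No constant depends on $R$.

\emph{Step 5: conclusion.} Set
\[
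 S_a=E_{0,a}+\sum_{\lambda\le R}E_{\lambda,a}
 +\sum_{j\le J}\ \sum_{\mathbf a:\,a_j=a}P_{\mathbf a}.
\]
The number of words is finite. By \eqref{eq:BV}, \eqref{eq:error} and
\eqref{eq:main}, the operators $S_a(D_u)$ are bounded on $L^p$ uniformly in $R$.
Adding \eqref{eq:low} to the sum of the identities \eqref{eq:product}, and using
\eqref{eq:difference}, we find
\begin{equation}\label{eq:factor}
 \phi(\Lambda/R)U(\tau,\Lambda)=\sum_a\bigl[S_a(\tau)U(\tau,\Lambda_a)\bigr]\chi_a.
\end{equation}
For fixed $R$, each bracket is bounded on $L^2(\Sph)$ uniformly in $\tau$.

Let $T_a=\FF_{\Lambda_a}^{-1}\chi_a\FF_{\Lambda_0}=W_{\Lambda_a}\chi_a(D)$,
which is bounded on $L^p$. We claim that
\begin{equation}\label{eq:operator}
 \UU\phi(\Lambda/R)W_\Lambda f=\sum_aS_a(D_u)\,\UU T_af,\qquad
 f\in\mathcal D_{\Lambda_0}.
\end{equation}
Take $f=hY$ with $\Lambda_0Y=\mu Y$. On the right side, replace $T_a$ by
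$\phi(\Lambda_a/R')T_a$. As $R'\to\infty$, the modified sum tends to the
original one in $L^p$, by Lemma~\ref{lem:calculus}. By Lemma~\ref{lem:symbol},
its Fourier transform is
\[
 \frac{\widehat{\UU h}(\tau)}{U(\tau,\mu)}
 \sum_a\bigl[S_a(\tau)U(\tau,\Lambda_a)\bigr]\phi(\Lambda_a/R')\chi_aY.
\]
By \eqref{eq:factor}, this converges in $L^2$ to the Fourier transform of the
left side of \eqref{eq:operator}. The claim follows.

Thus $\|\phi(\Lambda/R)W_\Lambda f\|_p\le C\|f\|_p$ on
$\mathcal D_{\Lambda_0}$, uniformly in $R$. Letting $R\to\infty$, we finish the
proof by Fatou's lemma and density.
\end{proof}

\section{Induction on subsystems and sharpness}\label{sec:proof}

We first check that subsystems inherit \eqref{eq:hardy}. Let $X\ne\{0\}$ be a
cluster subspace. Choose $e\in X$ outside every $X_j$ that does not contain
$X$. The terms of $\mathbf A$ and $V$ that are absent from $H_X$ tend to zero at
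$x+Re$ as $R\to\infty$, locally uniformly in $x$. Translating test functions, we
obtain \eqref{eq:hardy} for $H_X$. Dilating them in the directions of $X$, we
obtain it for $H^X$. The definitions give
\begin{equation}\label{eq:tensor}
 p_*(H^X)\ge p_*(H),\qquad W_+(H_X)=W_+(H^X)\otimes I.
\end{equation}

\begin{proposition}\label{prop:sufficient}
Under \eqref{eq:hardy}, the operator $W_+(H)$ exists, is unitary, and is bounded
on $L^p(\R^n)$ for $p_*'<p<p_*$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. If the family $\{X_j\}$ is empty, then $W_+=I$.

\emph{Step 1: dimension one.} Here $H$ is the direct sum of the Friedrichs
operators $-\partial_r^2+a_\pm r^{-2}$ on the two half lines, with
$a_\pm>-\frac14$. These are the operators $r^{1/2}h_\nu r^{-1/2}$ with
$\nu=(a_\pm+\frac14)^{1/2}$. The free operator has the same form on even and on
odd functions, with orders $\mu=-\frac12$ and $\mu=\frac12$. By
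\eqref{eq:scalar}, $W_+$ exists and is unitary, and it is a $2\times2$ matrix
whose entries are multiples of $r^{1/2}\HH_\nu\HH_\mu r^{-1/2}$. For
$\mu,\nu\ge-\frac12$, these operators are bounded on $L^p(dr)$, $1<p<\infty$, by
the Hankel transplantation theorem \cite[Corollary~1.4]{Stempak}.

\emph{Step 2: local models.} Let $n\ge2$. Existence and unitarity follow from
Proposition~\ref{prop:L2}. If $X=\bigcap_jX_j\ne\{0\}$, then $H=H_X$, and
\eqref{eq:tensor} reduces the claim to a lower dimension. We may thus assume
that $\{0\}$ is a cluster subspace. Let $\Lambda$ be the angular operator of
$H$, and fix
\[
 2<p<s_3<s_2<s_1<s_0<p_*.
\]

Given $\omega\in\Sph$, keep in \eqref{eq:H} only the terms with
$\omega\in X_j$. The result is either $-\Delta$ or an operator $H_X$ with
$\omega\in X$. By induction and \eqref{eq:tensor}, its angular operator is
$s_0$-regular. The omitted terms are smooth near $\omega$, and the omitted
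vector potential is a gradient there. By compactness we obtain a finite open
cover $\{O_k\}$ of $\Sph$, together with $s_0$-regular angular operators
$\Lambda_k$ and functions $q_k,\varphi_k\in C^\infty(\Sph;\R)$, such that the
coefficients of $\Lambda^2$ agree on $O_k$ with those of
\[
 e^{-i\varphi_k}(\Lambda_k^2+q_k)e^{i\varphi_k}.
\]
Put $\kappa=\gamma^2+1+\max_k\|q_k\|_\infty$.

\emph{Step 3: the smooth interactions.} Let $\omega_0\in O_k$. By
Lemma~\ref{lem:sobolev}, the lowest eigenvalue of $\Lambda_k$ exceeds
$\gamma-n/s_0$. Lemma~\ref{lem:constant} then shows that
\[
 \Lambda'=(\Lambda_k^2+\kappa+q_k(\omega_0))^{1/2}
\]
is $s_1$-regular. Moreover, $\Lambda'^2\ge\gamma^2+1$.

Choose coordinates $\xi=(\xi',\xi_n)$ in which $\omega_0=(0,1)$, and set
\[
 q^\epsilon(\xi)=\ind_{\{\xi_n>0\}}\,\phi\Bigl(\frac{|\xi'|}{\epsilon\xi_n}\Bigr)
 \bigl(q_k(\xi)-q_k(\omega_0)\bigr).
\]
The homogeneous function $q^\epsilon(\epsilon\xi',\xi_n)$ is $O(\epsilon)$ in
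$C^n(\Sph)$. Multiplier norms are invariant under linear changes of variables,
so $\|q^\epsilon(D)\|_{s_2\to s_2}=O(\epsilon)$. For small $\epsilon$,
Lemma~\ref{lem:small} and \eqref{eq:gauge} show that
\[
 e^{-i\varphi_k}(\Lambda'^2+q^\epsilon)^{1/2}e^{i\varphi_k}
\]
is $s_2$-regular. It is bounded below by $\gamma$, and near $\omega_0$ its
coefficients are those of $(\Lambda^2+\kappa)^{1/2}$.

\emph{Step 4: conclusion.} By Proposition~\ref{prop:gluing},
$(\Lambda^2+\kappa)^{1/2}$ is $s_3$-regular. The lowest eigenvalue of $\Lambda$
satisfies $\nu_1>\gamma-n/p$. This is trivial for $n=2$, and for $n\ge3$ it
follows from $p<p_*$ and $\gamma-\nu_1=\sigma_{\{0\}}$. By
Lemma~\ref{lem:constant}, $\Lambda$ is $p$-regular.
\end{proof}

\begin{proposition}\label{prop:necessary}
If $2<p<\infty$ and $W_+(H)$ is bounded on $L^p$, then $p<p_*$.
\end{proposition}

\begin{proof}
Let $X$ be a cluster subspace with $n_X\ge3$. It suffices to show that
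$e^{-H^X}$ maps $L^2$ into $L^p$, since Lemma~\ref{lem:sobolev}(ii) in dimension
$n_X$ then gives $\sigma_X<n_X/p$. For $X=\{0\}$ this follows from
Lemma~\ref{lem:sobolev}(i).

Otherwise choose $e$ as at the beginning of this section. Let $H_R$ be the
translate of $H$ whose coefficients are evaluated at $x+Re$. Take $G=G_{2n}$ in
\eqref{eq:G}, with $\rho=1$. By Lemma~\ref{lem:sobolev}(i),
\[
 \|G(\sqrt{H_R+1})f\|_p\le C\|f\|_2
\]
uniformly in $R$. Suppose that $f$ is supported in $\{|x|<r_0\}$, with
$r_0\ge1$. For large $R$, the coefficients of $H_R$ agree on $\{|x|<3r_0\}$ with
those of $e^{-i\varphi_R}(H_X+q_R)e^{i\varphi_R}$, where
$\varphi_R,q_R\in C_c^\infty(\R^n;\R)$ tend to zero uniformly. By the Euclidean
version of Lemma~\ref{lem:local},
\[
 G(\sqrt{H_R+1})f=e^{-i\varphi_R}G(\sqrt{H_X+q_R+1})e^{i\varphi_R}f
 \longrightarrow G(\sqrt{H_X+1})f
\]
in $L^2$. By Fatou's lemma and density, $G(\sqrt{H_X+1})$ is bounded from $L^2$
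to $L^p$. The same is then true of $e^{-H_X}=e^{-H^X}\otimes e^\Delta$. Testing
on product functions gives the required property of $e^{-H^X}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
By complex conjugation it suffices to treat $W_+$.
Proposition~\ref{prop:sufficient} and duality give the bounds for $W_+$ and
$W_+^*$ when $p_*'<p<p_*$. The identities $W_+^*W_+=W_+W_+^*=I$ hold on
$L^2\cap L^p$, and hence on $L^p$. Conversely, if both operators are bounded on
$L^p$, then $W_+$ is bounded on $L^p$ and on $L^{p'}$. For $p\ne2$,
Proposition~\ref{prop:necessary} gives $\max\{p,p'\}<p_*$. For $p=2$ this
inequality is clear from \eqref{eq:pstar}.
\end{proof}

\section{Dispersion and transference}\label{sec:applications}

\begin{corollary}[Equivalence of spectral estimates]\label{cor:transfer}
Assume \eqref{eq:hardy} and let $p,q\in(p_*',p_*)$. There is $C=C(H,p,q)$ such
that, for every bounded Borel function $m$,
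\[
 C^{-1}\|m(-\Delta)\|_{p\to q}\le\|m(H)\|_{p\to q}\le C\|m(-\Delta)\|_{p\to q}.
\]
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:range} with the identities
$m(H)=W_+m(-\Delta)W_+^*$ and $m(-\Delta)=W_+^*m(H)W_+$.
\end{proof}

The choice $m(\lambda)=e^{-it\lambda}$ proves Corollary~\ref{cor:dispersive},
and shows that its rate is optimal. We record three further consequences. For
$n\ge3$, inequality \eqref{eq:coercive} applied to the subsystems gives
$\sigma_X<(n_X-2)/2$, so that $p_*>2n/(n-2)$.

\begin{enumerate}
\item[(a)] \emph{Strichartz estimates.} Let $n\ge3$. All the free estimates of
\cite{KT} hold for $e^{-itH}$, including the inhomogeneous double endpoint
estimate, because their spatial exponents lie in
$[\frac{2n}{n+2},\frac{2n}{n-2}]$.

\item[(b)] \emph{Uniform Sobolev inequality.} For $n\ge3$, the theorem of
Kenig--Ruiz--Sogge \cite{KRS} yields
\[
 \sup_{z\notin[0,\infty)}\|(H-z)^{-1}\|_{\frac{2n}{n+2}\to\frac{2n}{n-2}}<\infty.
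\]

\item[(c)] \emph{Bochner--Riesz means.} For $p_*'<p<p_*$ and $b\ge0$, the
operator $(1-H)_+^b$ is bounded on $L^p$ exactly when $(1+\Delta)_+^b$ is. For
the $N$ anyon operator on $\R^{2N}$, the summability problem is therefore the
Euclidean one for every $1<p<\infty$.
\end{enumerate}

For identical particles, $W_\pm$ commutes with permutations. It thus restricts
to an isomorphism of the symmetric and of the antisymmetric subspace of $L^p$,
for $p_*'<p<p_*$.

\end{document}
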